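\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\bX}{\mathbf X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Thin vortex tubes of general shape]{Thin vortex tubes of general shape and the local induction law for 3D incompressible Euler equations}
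\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma_0\subset\R^3$ be a smooth embedded closed curve with nowhere vanishing curvature. For every $a>0$ and all small $\ep$ we construct a finite energy Lipschitz solution of the incompressible Euler equations on the time interval $[0,\ep^a]$. Its vorticity consists of a patch of radius $\ep$ around a moving curve and a weak sheath, whose support shrinks to the curve and whose total vorticity tends to zero. The curve starts within $O(\ep)$ of $\gamma_0$ and moves along its binormal with the speed of order $|\ln\ep|$ predicted by Da Rios, up to a bounded error. No symmetry or analyticity is assumed. The vortex filament conjecture concerns times of order $1/|\ln\ep|$, and we reach this scale up to a factor $\ep^{o(1)}$. The proof avoids the instabilities of curved vortices by using superpositions of time exponentials whose exponents lie in a cone.
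\end{abstract}

\maketitle

\section{Introduction and main results}

We consider an ideal incompressible fluid filling $\R^3$. Its velocity $u$ and pressure $P$ satisfy
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u=-\nabla P,\qquad \nabla\cdot u=0 .
\end{equation}
For flows of finite energy, an equivalent system for the vorticity $\omega=\curl u$ is
\begin{equation}\label{vort}
\partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u,\qquad u=\curl(-\Delta)^{-1}\omega .
\end{equation}

\subsection{The vortex filament conjecture}
Suppose that $\omega$ is concentrated in a tube of radius $\ep$ and circulation $2\pi$ around a closed curve $\Gamma(t,s)$, parametrized by arclength. According to a formal computation that goes back to Da Rios \cite{DR}, the curve obeys the \emph{local induction law}
\begin{equation}\label{lia}
\partial_t\Gamma=\tfrac12|\ln\ep|\,\partial_s\Gamma\times\partial_s^2\Gamma+O(1).
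\end{equation}
In the time $\tau=\frac12|\ln\ep|t$ the limit is the binormal curvature flow
\begin{equation}\label{bf}
\partial_\tau\gamma=\partial_s\gamma\times\partial_s^2\gamma=\kappa\bb ,
\end{equation}
where $\kappa$ is the curvature and $(\bt,\bn,\bb)$ is the Frenet frame. Finer formal expansions can be found in \cite{CT,KM,Gi}. The vortex filament conjecture asks for true solutions of \eqref{vort} that stay concentrated near a given solution of \eqref{bf}.

Jerrard and Seis \cite{JS} derived \eqref{bf} under the assumption that the vorticity remains suitably concentrated. The unconditional results in the literature rely on a symmetry that makes the problem two-dimensional. For circles see \cite{Fr,BCM,GJZ}. Helices were treated by D\'avila, del Pino, Musso and Wei \cite{DDMW}, and Cao and Wan \cite{CW} constructed helical vortex patches with cross-section of diameter of order $\ep$; see also \cite{DLM,AMY}. The present paper starts from the question whether tubes such as those of \cite{CW} exist around a curve with no symmetry.

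For general curves, the analogue of the conjecture for the Gross--Pitaevskii equation was recently proved in \cite{DJMW}, where the Euler case is recorded as open. There are short time results for viscous filaments \cite{BGH,FIV}, and analytic vortex sheets have been desingularized in \cite{EFM}. For a thin tube, the local theory of three-dimensional vortex patches \cite{GSR} does not go beyond the turnover time $\ep^2$ of the core. In that time the tube moves by much less than its radius. Moreover, the normal mode analysis of Fukumoto and Hattori \cite{FH} shows that a curved core has short wave instabilities with $e$-folding time of order $\ep$. One therefore cannot expect an approximate solution with error $O(\ep^N)$, combined with a stability estimate, to give information for $t\gg\ep|\ln\ep|$.

\subsection{Lagrangian equation for vortex tubes}
Let $\T=\R/2\pi\mathbb Z$, $D=\{y\in\R^2:|y|\le1\}$, $\tilde D=\{1\le|y|\le2\}$, $M=D\times\T$ and $\tilde M=\tilde D\times\T$. We write $(r,\theta)$ for the polar coordinates of $y$ and $J$ for the counterclockwise rotation by $\pi/2$. Fix $\delta>0$. A pair $\bX=(X,\tilde X)$ of orientation preserving embeddings $X:M\to\R^3$ and $\tilde X:\tilde M\to\R^3$ with disjoint images defines a divergence free field $\omega=\omega^c+\omega^s$ by
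\begin{equation}\label{omega}
\int\omega^c\cdot\phi=2\int_M\partial_sX\cdot\phi(X)\,dy\,ds,\qquad
\int\omega^s\cdot\phi=2\delta\int_{\tilde M}\partial_s\tilde X\cdot\phi(\tilde X)\,dy\,ds .
\end{equation}
We call these two parts the \emph{core} and the \emph{sheath}. Let $u=u^c+u^s$ be the corresponding velocity, and set $F(\bX)=(u\circ X,u\circ\tilde X)$. We shall solve
\begin{equation}\label{lag}
\big((\partial_t+W)X,\ \partial_t\tilde X\big)=F(\bX),\qquad W=\Omega(t,|y|^2)\,\partial_\theta+\mu(t,y,s)\,\partial_s .
\end{equation}
The flow of $W$ preserves $M$ and the form $\beta=2\,dy_1\wedge dy_2$. Composing $X$ with this flow therefore leaves $\omega$ unchanged and removes $W$ from \eqref{lag}. If $u$ is Lipschitz, differentiating \eqref{omega} in time then gives \eqref{vort} in the sense of distributions. Thus $\Omega$ and $\mu$ are at our disposal.

\subsection{Main results}

\begin{theorem}\label{main}
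$\mathrm{[Existence\ and\ law\ of\ motion]}$ Let $\gamma_0:\T\to\R^3$ be a smooth embedded curve, parametrized by arclength, with nowhere vanishing curvature. Let $0<a<1$. If $b>0$ is small enough and $\delta=\ep^b$, then for all small $\ep$ there exist a solution
\[
u\in L^\infty\big(0,\ep^a;L^2\cap W^{1,\infty}(\R^3)\big)
\]
of \eqref{euler}, with vorticity $\omega^c+\omega^s$ of the form \eqref{omega}, and a smooth family of closed curves $\Gamma(t,\cdot)$, such that the following hold for $0\le t\le\ep^a$.
\begin{enumerate}
\item The core has circulation $2\pi$. Its support is a solid torus lying between the tubes of radii $\ep\pm\ep^{3/2}$ around $\Gamma(t)$. On this torus $\omega^c=2\ep^{-2}(\bt+O(\ep^{1/2}))$, where $\bt$ is the tangent at the nearest point of $\Gamma(t)$.
\item The sheath is supported at distance between $\delta^2/2$ and $3\delta^2$ from $\Gamma(t)$, and on its support $\omega^s=2\delta^{-3}(\bt+o(1))$. Moreover $\int|\omega^s|\le C\delta$, and $|u^s|\le C$ on the core.
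\item $|\partial_s\Gamma|=1+O(\ep)$, and for every $q$,
\begin{equation}\label{law}
\big\|\partial_t\Gamma-\tfrac12|\ln\ep|\,\partial_s\Gamma\times\partial_s^2\Gamma\big\|_{C^q(\T)}\le C_q .
\end{equation}
If $\gamma$ is the solution of \eqref{bf} with $\gamma(0)=\gamma_0$, then
\begin{equation}\label{track}
\big\|\Gamma(t)-\gamma(\tfrac12|\ln\ep|t)\big\|_{C^q(\T)}\le C_q(t+\ep).
\end{equation}
\end{enumerate}
The constants $C$ and $C_q$ depend only on $\gamma_0$ and $q$.
\end{theorem}

The length and the circulation have been normalized by scaling. Curves with nowhere vanishing curvature form an open dense set, so every knot type is covered. By the usual energy estimate, $u$ is the only solution in its class with its initial value. During the time $\ep^a$ the core turns about $\ep^{a-2}$ times and travels about $\ep^{a-1}|\ln\ep|$ times its radius. The interval contains about $\ep^{a-1}$ of the $e$-folding times found in \cite{FH}.

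\begin{remark}
Since the constants do not depend on $a$, a diagonal argument gives the same conclusions on an interval of length $\ep^{o(1)}$, with some $\delta\to0$. This falls short of the vortex filament conjecture, which requires an interval of length $c/|\ln\ep|$. On our interval the displacement of the curve is much larger than its thickness, but it still tends to zero. We also choose the initial data, and we make no claim of stability.
\end{remark}

\begin{remark}
The sheath has the same orientation as the core and affects \eqref{lia} only through the bounded term. Its purpose is the following. The nonlocal part of the Biot--Savart law stretches a filament at a rate that varies along the curve \cite{KM}, whereas the pressure keeps the cross-section of the core uniform. In our expansion this conflict appears as one scalar solvability condition at each order, and we use the sheath to satisfy it. We do not know whether the sheath can be removed.
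\end{remark}

The proof has three steps. First we construct an approximate solution with error $\ep^N$. Different layers of the sheath rotate at different rates, so its initial shape can be chosen to prescribe any finite number of time derivatives of the normal velocity that it induces on the core.

Next we reduce the error to $\exp(-\ep^{-c})$ with $c$ large. We do not solve an initial value problem here. The correction is a superposition of exponentials $e^{\nu t+iks}$, where $\operatorname{Re}\nu$ is large compared with $|k|$ and at least of order $|\nu|/|\ln\ep|$. Such functions form an algebra, and at these frequencies the curved tube is a small perturbation of the straight one. The key point is that the function $t$ can be approximated by exponentials in such a cone with the required accuracy, at only a logarithmic cost in norm (Lemma \ref{clock}).

Finally, the remaining error is so small that the crudest Gronwall estimate gives an exact solution.

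\begin{remark}
Several ingredients are classical. Viewing the Lagrangian equation as an ordinary differential equation goes back to Ebin and Marsden \cite{EM}. Labels similar to those in \eqref{lag} are used formally in \cite{Gi}. The neutral stability of the straight tube with uniform vorticity is due to Kelvin \cite{Ke}; see \cite{GS} for other profiles. Shrinking strips of analyticity come from the Cauchy--Kowalevski theory \cite{Ni}, and the use of analyticity to make fast oscillations exponentially small is familiar from averaging theory \cite{Ne}. An approximation of arbitrary order followed by a linear estimate with polynomial loss is also the scheme of \cite{DJMW}.
\end{remark}

Section 2 describes the Biot--Savart operator of a thin tube. The approximate solution is built in Section 3, and the linearized equation is solved in Section 4. Section 5 completes the proof.

\section{Structure of the Biot--Savart operator of a thin tube}

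Throughout the paper
\[
\lambda=|\ln\ep|,\qquad t_*=\ep^a,\qquad \delta=\ep^b,\qquad \sigma=\delta^3,\qquad \Lambda=\delta^5/t_*,\qquad \br k=1+|k| .
\]
Constants $C$ do not depend on $\ep$. We write $f\lesssim g$, or $f=O_*(g)$, if $|f|\le C\delta^{-c}g$ with an exponent $c$ that does not depend on $b$. Powers of $\lambda$ are thus $O_*(1)$. The number $b$ is chosen last, so that every quantity $O_*(1)$ that occurs is $o(\Lambda^{1/8})$. A quantity is \emph{polynomially bounded} if it is at most $C\ep^{-c}$, with $c$ independent of $b$ and of the order $N$ of the approximation.

\subsection{Analyticity}
For a normal frame $e=(e_1,e_2)$ and $x\in\R^2$ we write $x\cdot e=x_1e_1+x_2e_2$. Frames are oriented by $e_1\times e_2=\bt$. Let $e^0$ be a frame along $\gamma_0$, and choose $r_0$ so that $\Phi_*(x,s)=\gamma_0(s)+x\cdot e^0(s)$ is an embedding for $|x|\le2r_0$. Put $X_*=\Phi_*(\ep y,s)$ and $\tilde X_*=\Phi_*(\delta^2y,s)$.

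A family $\bX_p=(\Phi_p\circ X_*,\tilde\Phi_p\circ\tilde X_*)$, with $p$ in a polydisc centered at $0$, is called \emph{admissible} if the maps $\Phi_p,\tilde\Phi_p:\R^3\to\C^3$ have the following properties.
\begin{itemize}
\item They are holomorphic in $p$, real for real $p$, and equal to the identity outside a fixed ball.
\item They differ from the identity by at most $\delta^2/10$ in $C^0$ and by $o(1)$ in $C^1$.
\item The derivatives of order at most $6$ are polynomially bounded for $\Phi_p$, and are $O_*(1)$ for $\tilde\Phi_p$.
\end{itemize}

The matrix $G=\det(d\Phi)\,d\Phi^{-1}d\Phi^{-T}$ is then uniformly close to the identity. Let $U=X_*(M)$ and $0\le j\le4$. For $f\in H^j(U)$, extended by zero, the solution $\varphi\in\dot H^1(\R^3)$ of $\dv(G\nabla\varphi)=\dv f$ satisfies
\begin{equation}\label{ell}
\|\nabla\varphi\|_{H^j(U)}+\|\nabla\varphi\|_{H^j(\R^3\setminus U)}\le C\ep^{-c}\|f\|_{H^j(U)} .
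\end{equation}
This is the standard estimate for a transmission problem. The Lax--Milgram lemma gives the case $j=0$. One then differentiates along vector fields tangent to $\partial U$, and recovers the normal derivatives on each side from the equation.

\begin{lemma}\label{holo}
Let $\bX_p$ be admissible and $q\in\{3,4,5\}$. The map $(p,\xi)\mapsto F(\bX_p+\xi)$ extends from real arguments to a polynomially bounded holomorphic map with values in $H^q(M)\times H^q(\tilde M)$, defined for $\|\xi\|_{H^q}\le\ep^c$. At $\xi=0$, the derivative of $u\circ\tilde X$ with respect to $\tilde X$ has norm $O_*(1)$ on $H^3(\tilde M)$. For real arguments, $u\in L^2\cap W^{1,\infty}$.
\end{lemma}

\begin{proof}
Using a linear extension operator from $U$, write the perturbed core as $X=\Psi\circ X_*$, where $\Psi-\Phi_p$ is compactly supported and small in $H^q(\R^3)$. We have $\int\nabla u^c:\nabla\phi=\int\omega^c\cdot\curl\phi$ for test fields $\phi$. After a change of variables, each component $\varphi$ of $u^c\circ\Psi$ solves $\dv(G_\Psi\nabla\varphi)=\dv f$. Here $f$ is supported in $U$, and $G_\Psi$ and $f$ are rational functions of $d\Psi$. Since $H^{q-1}$ is an algebra, \eqref{ell} and a Neumann series in $G_\Psi-G$ solve this equation, holomorphically in $(p,\xi)$, with $\nabla\varphi\in H^{q-1}$ on both sides of $\partial U$. In particular $\nabla\varphi$ is bounded.

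The same argument applies to $u^s\circ\tilde X$, with powers of $\delta$ in place of powers of $\ep$. The terms $u^c\circ\tilde X$ and $u^s\circ X$ are integrals of the Biot--Savart kernel at $X-\tilde X$. This vector is within $\delta^2/4$ of a real vector of length at least $\delta^2-\ep$. There the kernel is holomorphic and its derivatives are $O_*(1)$.
\end{proof}

\subsection{Asymptotic expansion}
Let $\Gamma$ be a smooth embedded closed curve with normal frame $e$. Write $D_s=|\partial_s\Gamma|^{-1}\partial_s$, and let $\mathfrak a=D_se_1\cdot e_2$ be the twist of the frame. For $\Sigma=D$ or $\tilde D$, consider the curves $s\mapsto\Gamma+\eta Y'(y',s)\cdot e$, $y'\in\Sigma$, each carrying circulation $2\,dy'$. Let $\mathsf u(y,s)$ be their total velocity at the point $\Gamma+\eta Y(y,s)\cdot e$, where $y$ ranges over $D$ or $\tilde D$. All data may depend smoothly on a parameter $p$ near $0\in\R^d$.

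\begin{lemma}\label{expand}
Assume that either $Y=Y'$ and $Y|_{p=0}=y$, or $Y$ and $Y'$ have disjoint ranges at $p=0$. Then $\eta\mathsf u$ has a uniform asymptotic expansion to all orders in powers of $(\eta,p)$. The coefficients are affine in $\ln\eta$ and smooth in $(y,s)$ up to the boundary. With $\ln\eta$ held fixed, the expansion of $\mathsf u$ is invariant under $(\eta,Y,Y')\to(-\eta,-Y,-Y')$. It begins with
\begin{equation}\label{lead}
\mathsf u=\eta^{-1}\mathsf B\cdot e+\frac{|\Sigma|}\pi\Big(\tfrac12|\ln\eta|\,\kappa\bb+\mathcal N[\Gamma]\Big)+\mathsf K+\mathsf w\,\bt+O(\eta|\ln\eta|).
\end{equation}
Here $\mathcal N[\Gamma](s)$ is the finite part of the Biot--Savart integral of $\Gamma$, $\mathsf K$ is a normal field determined by $\kappa\bn$, $Y$ and $Y'$, and with $\Delta=Y(y)-Y'(y')$,
\[
\mathsf B=\frac1\pi\int_\Sigma\frac{J\Delta}{|\Delta|^2}\,dy',\qquad
\mathsf w=\frac1\pi\int_\Sigma\frac{(D_sY'+\mathfrak aJY')\wedge\Delta}{|\Delta|^2}\,dy' .
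\]
\end{lemma}

\begin{proof}
Consider a single curve $\mathcal C$, and let $\rho=\operatorname{dist}(x,\mathcal C)$. By the Morse lemma with parameters, there is a coordinate $\varsigma$ on $\mathcal C$ near the closest point in which $|x-\mathcal C|^2=\rho^2+\varsigma^2$. Up to a smooth function, the velocity of $\mathcal C$ is therefore $\int f(x,\varsigma)(\rho^2+\varsigma^2)^{-3/2}\chi(\varsigma)\,d\varsigma$, where $\chi$ is an even cutoff and $f(x,0)=0$ on $\mathcal C$. Expand $f$ in powers of $\varsigma$. Modulo smooth functions, the constant term gives a multiple of $\rho^{-2}$, odd powers give nothing, and $\varsigma^{2i}$ with $i\ge1$ gives a multiple of $\rho^{2i-2}\ln\rho$. Thus for any $q$ the velocity has the form
\begin{equation}\label{line}
f_1\rho^{-2}+f_2\ln\rho+f_3,\qquad f_1|_{\mathcal C}=0,
\end{equation}
with $f_i$ of class $C^q$ in $x$ and in the parameters.

At our point $\rho^2=\eta^2\mathfrak q(\Delta)$, where $\mathfrak q$ is a quadratic form with smooth coefficients that equals $|\Delta|^2$ at $\eta=0$. Taylor's formula now gives the expansion in the case of disjoint ranges. In the other case $\Delta=(I+O(p))(y-y')$ with a smooth matrix, and the Taylor remainders are integrable in $y'$. Regard $w=y-y'$ as a complex number. The Taylor coefficients are sums of smooth functions of $(y,y',s)$ times $\ln|w|$ or $w^i\bar w^j$, with $i+j\ge-1$. If $i<0$, the last kernel is a multiple of a derivative of $\bar w^j/w$, and the case $j<0$ is conjugate. The Cauchy transform and the logarithmic potential preserve $C^\infty(\Sigma)$, so the integrals are smooth up to the boundary. The invariance holds because \eqref{line} depends only on $\eta Y$ and $\eta Y'$.

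The first terms of \eqref{line} are classical \cite{CT}. For circulation $2$ and normal offset $\vec\rho$, they are $\pi^{-1}$ times
\[
\rho^{-2}\bt\times\vec\rho+\tfrac12|\ln\rho|\,\kappa\bb+\mathcal N[\mathcal C]+(\text{a normal field homogeneous of degree $0$ in }\vec\rho\,).
\]
The curve with label $y'$ has unit tangent $\bt+\eta(D_sY'+\mathfrak aJY')\cdot e+O(\eta^2)$. Integrating in $y'$ gives \eqref{lead}.
\end{proof}

Write $\psi=|y|^2$. If $\Sigma=D$ and $Y=Y'=e^{\varpi(\psi,s)J}y$, direct integration gives
\begin{equation}\label{ampere}
\mathsf B=JY,\qquad \mathsf w=\mathfrak a(1-\psi)+\int_\psi^1D_s\varpi\,d\psi' .
\end{equation}

\subsection{The planar linearized operator}
Let $\Theta$ be the Lie derivative along $\partial_\theta$. A field has \emph{angular mode} $l$ if $\Theta Z=ilZ$, and it is \emph{axisymmetric} if $l=0$. Let $\mathsf Q$ be the operator on $L^2(D;\C^2)$ that extends a field by zero, applies the planar Leray projection, and restricts to $D$. A displacement $Z$ changes the Eulerian velocity of the planar vortex by $-2\mathsf QJZ$. Hence the derivative of $Y\mapsto\mathsf B-\partial_\theta Y$ at $Y=Y'=y$ is
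\[
\cL=-\Theta-2\mathsf QJ .
\]

\begin{lemma}\label{planar}
The operator $\cL$ annihilates constants, and its range consists of fields with zero mean. On fields with zero mean and no axisymmetric part, it has an inverse that is bounded on $L^2$ and preserves $C^\infty(D)$. For radial functions $\varrho$ and $\varpi$ one has $\cL(\varrho y+\varpi Jy)=-2\varrho Jy$.
\end{lemma}

\begin{proof}
Decompose $L^2=E_0\oplus E_1\oplus E_2$, where $E_0=\nabla H^1_0$, $E_1=JE_0$, and $E_2$ consists of gradients of harmonic functions. The three projections preserve $C^\infty(D)$, and $\mathsf Q$ equals $0$, $1$ and $\frac12$ on the three summands. So $\mathsf QJ$ maps $E_0$ to $E_1$ and $E_1$ to $0$. On $E_0\oplus E_1$ it is therefore nilpotent, and there $\cL^{-1}=-\Theta^{-1}+2\Theta^{-2}\mathsf QJ$ on nonzero modes. On mode $l$ of $E_2$ one has $J=-i\operatorname{sgn}l$, so $\cL=-i(l-\operatorname{sgn}l)$. The modes $\pm1$ of $E_2$ are the constants. Finally, $\varrho y\in E_0$ and $\varpi Jy\in E_1$.
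\end{proof}

\section{Construction of approximate solutions}

We shall use a complex time $z$ and a complex shift $\vartheta$ of $s$, with
\[
(z,\vartheta)\in\mathcal D=\{|z|\le4t_*/\delta,\ |\vartheta|\le4\sigma\}.
\]
The shift is applied to the core only.

\begin{proposition}\label{approx}
Given $N$, let $b$ be small enough. There are real $\Gamma,e,Z,\Omega_1,\mu,\tilde X^a$, polynomial in $t$ and, except for $\tilde X^a$, trigonometric polynomials in $s$, with the following properties. Put
\[
X^a=\Gamma+\ep(y+\ep Z)\cdot e,\qquad W=\ep^{-2}\partial_\theta+W_1,\qquad W_1=\Omega_1(t,\psi)\partial_\theta+\mu\partial_s,
\]
and $\cJ=\ep^{-2}\det dX^a$. Evaluate all functions at time $z$, and those on the core at $s+\vartheta$. Then, uniformly on $\mathcal D$:
\begin{enumerate}
\item[(i)] $\bX^a=(X^a,\tilde X^a)$ is admissible, and $\tilde X^a=\tilde X_*+O(\delta^3)$ in $C^1(\tilde M)$.
\item[(ii)] $(e_1,e_2,\partial_s\Gamma)$ is orthonormal up to $O(\ep^3)$, and
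\[
Z=Z_0+O_*(\ep),\qquad \cJ=1+\ep^2\cJ_2+O_*(\ep^3),\qquad \mu=\mu_0+O_*(\ep).
\]
Here $Z_0$ is even in $y$, $\cJ_2$ and $\mu_0$ are radial in $y$, and $Z_0,\cJ_2,\mu_0,\Omega_1$ are $O_*(1)$. These bounds also hold for derivatives in $(y,s)$ of any fixed order.
\item[(iii)] The error $\mathbf r=F(\bX^a)-((\partial_t+W)X^a,\partial_t\tilde X^a)$ satisfies $\|\mathbf r\|_{H^4}\le\ep^N$.
\end{enumerate}
For $0\le t\le t_*$ the curve $\Gamma$ satisfies Theorem \ref{main}(3), and $|u^s\circ X^a|\le C$ with $C$ depending only on $\gamma_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the formal problem.} Let $T=t/\delta^4$. We use formal power series in $\ep$ whose coefficients are Laurent series in $\delta$ with poles of finite order. The coefficients of the latter are power series in $T$, whose coefficients are smooth functions of the labels and polynomials in $\ln\ep$ and $\ln\delta$. A subscript $j$ denotes the coefficient of $\ep^j$. A bar denotes the axisymmetric part, and $\br{\cdot}_s$ the mean in $s$.

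To a curve $\Gamma$ near $\gamma_0$ we attach the frame $e$ obtained by rotating $(\bn,\bb)$ through the angle, of zero mean, for which the twist $\mathfrak a$ does not depend on $s$. For $\Gamma=\gamma_0$ this is our choice of $e^0$. We seek
\[
X=\Gamma+\ep Y\cdot e,\quad Y=y+\ep Z,\qquad \tilde X=\Gamma+\delta^2\tilde Y\cdot e,\qquad \Omega=\ep^{-2}+\sum_{j\ge0}\ep^{j-1}\Omega_{[j]},
\]
with $\Gamma|_{T=0}=\gamma_0$. Write $Z=Z^\sharp+\varrho y+\varpi Jy$, where $\varrho,\varpi$ are functions of $(T,\psi,s)$, and $Z^\sharp$ has zero mean on $D$ and no axisymmetric part.

Fix an integer $n$. Choose $\phi_i\in C_c^\infty(1,2)$ such that the matrix $(\int\phi_i(r)r^{-2l}dr)_{0\le i,l<n}$ is the identity. The initial position of the sheath is
\begin{equation}\label{init}
\tilde Y|_{T=0}=y+\delta\,\phi\,Jy,\qquad \phi=\sum_{i<n}\phi_i(r)\,c^i(s)\cdot y/r,
\end{equation}
with unknown series $c^i$, independent of $T$, with values in $\R^2$.

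By Lemma \ref{expand}, $F(\bX)$ is a well-defined formal series. For the interaction of the core and the sheath we take $\eta=\delta^2$ and treat $\ep/\delta^2$ as a parameter. Define $\mu$, and a vector field $E$ tangent to the discs, by
\[
u\circ X-\partial_tX-\Omega\,\partial_\theta X=dX(\mu\partial_s+E).
\]
Then
\[
\cJ=|\partial_s\Gamma|\,\big(1-\ep\kappa\bn\cdot(Y\cdot e)\big)\det\partial_yY,\qquad \cJ\mu=\det\partial_yY\ (u\circ X-\partial_tX)\cdot\bt .
\]
Since $\dv u=0$,
\begin{equation}\label{mass}
\partial_t\cJ+\Omega\,\partial_\theta\cJ+\partial_s(\cJ\mu)+\dv_y(\cJ E)=0 .
\end{equation}
This holds for actual embeddings, hence for the formal series. We impose the following equations.
\begin{enumerate}
\item[(I)] $\cJ E$ is axisymmetric.
\item[(II)] $\overline{\cJ E}\cdot Jy=0$.
\item[(III)] $\partial_t(\overline\cJ/|\partial_s\Gamma|)+\partial_s\overline{\cJ\mu}=0$.
\item[(IV)] $u\circ\tilde X-\partial_t\tilde X$ is parallel to $\partial_s\tilde X$.
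\item[(V)] $|\partial_s\Gamma|\equiv1\pmod{T^{n+1}}$.
\end{enumerate}
By (III), (V) and the axisymmetric part of \eqref{mass}, $\dv_y\overline{\cJ E}\equiv0\pmod{T^n}$. Together with (I) and (II), this gives $E\equiv0\pmod{T^n}$.

\emph{Step 2: induction on the power of $\ep$.} Put $h=u^s\circ\Gamma$ and $V=\partial_t\Gamma$. Let $\mathcal V[\Gamma]$ be the sum of $\frac12\lambda\kappa\bb$, of $\mathcal N[\Gamma]$, and of the mean over $D$ of $\mathsf K$ for $Y=Y'=y$.

At the start of stage $j$ we know $\Gamma$, $\tilde Y$, $c^i$ and $Z$ to order $j-1$, except for $\varpi_{j-1}$ and $\br{\varrho_{j-1}}_s$. We also know $\Omega_{[i]}$ for $i<j-1$, and the sum $\Omega_{[j-1]}+2\br{\varrho_{j-1}}_s$. The word ``known'' refers to terms that have already been determined. Terms with a negative index are zero.

(a) By \eqref{lead} and \eqref{ampere}, and because $\partial_s\mathfrak a=0$, the coefficient of $\ep^j$ in (III) has the form
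\[
2\partial_t\partial_\psi(\psi\varrho_{j-1})+\partial_s\Big(\int_\psi^1D_s\varpi_{j-1}\,d\psi'+\big((\mathcal V+h-V)\cdot\bt\big)_j+g\Big)=\text{known}.
\]
Here $D_s$ refers to $\Gamma_0$, and $g$ depends only on $\varrho_{j-1}$ and known terms. The mean in $s$ determines $\br{\varrho_{j-1}}_s$, which we take to vanish at $T=0$. This also determines $\Omega_{[j-1]}$. We can then integrate in $s$, which introduces a free function of $(T,\psi)$. Differentiating in $\psi$ determines $\varpi_{j-1}$, normalized by $\br{\varpi_{j-1}}_s=0$; its periodicity fixes the $\psi$-derivative of the free function. Setting $\psi=1$ prescribes $((\mathcal V+h-V)\cdot\bt)_j$, which we normalize to have zero mean. For $j=0$ this quantity is zero.

(b) The coefficient of $\ep^j$ in $\ep\cJ E/|\partial_s\Gamma|$ is
\begin{equation}\label{ordj}
\cL Z_j-\Omega_{[j]}Jy+\Big(\big(\tfrac12\lambda\kappa\bb+\mathcal N+\mathsf K|_{Y=Y'=y}+h-V\big)^\perp\Big)_j+\text{known},
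\end{equation}
where $\perp$ denotes the components along $e$. We require its mean over $D$ to vanish. With (a), this is the coefficient of $\ep^j$ in an equation
\begin{equation}\label{curve}
\delta^{-4}\partial_T\Gamma=V=\mathcal V[\Gamma]+h+f,\qquad f_0=0,\quad f_j\ \text{known}.
\end{equation}
We solve it together with the coefficients of $\ep^j$ in (IV) and (V). Apart from known terms carrying a factor $\ep$, Lemma \ref{expand} gives
\begin{gather}
\partial_T\tilde Y=\frac{J\tilde Y}{|\tilde Y|^2}+O(\delta),\qquad
h=-\frac1{\pi\delta}\Big(\int_{\tilde D}\frac{J\tilde Y}{|\tilde Y|^2}\,dy\Big)\cdot e+O(\delta),\label{sheath}\\
\partial_s(V\cdot\bt)-\kappa|\partial_s\Gamma|\,V\cdot\bn\equiv0\pmod{T^n}.\label{inext}
\end{gather}
Here $O(\delta)$ stands for terms with a factor $\delta$, after $V$ has been replaced using \eqref{curve}. The coefficient of $\ep^0\delta^0$ in $\tilde Y$ is $\tilde Y^0=e^{TJ/r^2}y$. For this coefficient the integral in \eqref{sheath} vanishes.

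For fixed $j$ we use induction on the power of $\delta$, starting below the orders of all known terms. At order $\ep^j\delta^l$ the new unknowns are the coefficients of $\delta^l$ in $c^i$, of $\delta^{l+1}$ in $\tilde Y$, and of $\delta^{l+4}$ in $\Gamma$. The coefficient of $\tilde Y$ solves a linear differential equation in $T$. By \eqref{init} it equals a known term plus $\phi J\tilde Y^0$, where $\phi$ is formed with the new coefficients of $c^i$. The contribution of $\phi J\tilde Y^0$ to the frame components of $h$ is
\[
\frac1\pi\int_{\tilde D}\phi\,\frac{\tilde Y^0}{r^2}\,dy=\sum_{i<n}\int_1^2\phi_i(r)e^{TJ/r^2}c^i\,dr\equiv\sum_{i<n}\frac{T^i}{i!}J^ic^i\pmod{T^n}.
\]
This field is normal to $\gamma_0$. Since $\gamma_0$ has nowhere vanishing curvature, there is a unique choice of the new coefficients, with $(J^ic^i)\cdot e^0$ parallel to $\bn$, for which \eqref{inext} holds at this order. Integrating \eqref{curve} in $T$ then gives the new coefficient of $\Gamma$.

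(c) By Lemma \ref{planar}, equation (I) now determines $Z_j^\sharp$ from \eqref{ordj}. Equation (II) determines $2\varrho_j+\Omega_{[j]}$. Since $\Omega_{[j]}$ does not depend on $s$, stage $j$ is complete.

\emph{Step 3: properties of the series.} The equations and the normalizations are invariant under the change $(\ep,y)\to(-\ep,-y)$ in the core, and each stage has a unique solution. Hence $Z_0$ is even in $y$, $\cJ_1$ is odd in $y$, and $\Omega_{[0]}=0$. We put $\Omega_1=\Omega-\ep^{-2}$.

The next identities hold modulo $T^n$. By \eqref{ampere}, $\mu_0=\mathfrak a(1-\psi)$. The coefficient of $\ep^{-1}$ in \eqref{mass} gives $\partial_\theta\cJ_1=0$, so $\cJ_1=0$. The coefficient of $\ep^0$ shows that $\partial_\theta\cJ_2$ is radial, so it vanishes.

The term $\frac12\lambda\kappa\bb$ does not contribute to \eqref{inext}. The coefficient of $\ep^0\delta^0$ in $c^i$ therefore contains no logarithm. Modulo $T^n$, the corresponding coefficient of $h$ is a smooth function determined by $\gamma_0$.

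\emph{Step 4: truncation.} Let $N'$ be large and $n\ge2N'/a$. For small $b$ and $|t|\le8t_*/\delta$ we have $|T|\le\ep^{a/2}$. Truncate the series at orders $\ep^{N'}$, $\delta^{N'/b}$ and $T^{n+1}$. The orders of the poles in $\delta$ that occur do not depend on $b$. We apply Lemma \ref{expand}, treating the finitely many small monomials as parameters. For small $b$ and real $t$, it shows that the first equation of \eqref{lag} and (IV) hold with uniform error $O(\ep^{N'-4})$. To remove the tangential term in (IV), we compose $\tilde X$ before truncation with the formal flow of that term, which has the form $s\mapsto s+\delta^4T(\cdots)$.

Next discard the Fourier modes $|k|>1/\delta$ in $\Gamma,e,Z$ and $\mu$. These are finite sums whose coefficients are fixed smooth functions, so the change is smaller than every power of $\ep$. Polynomials in $t$ of fixed degree, and trigonometric polynomials of degree $O(1/\delta)$, satisfy on $2\mathcal D$ the same bounds as for real arguments. Thus Step 3 gives (ii).

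For (i), extend $Z$ to a field supported in $|y|\le2$ by a linear operator commuting with rotations. Define $\Phi\circ\Phi_*$ for $|x|\le r_0$ by
\begin{equation}\label{Phi}
\Gamma+\big(x+\ep^2Z(x/\ep)\big)\cdot e ,
\end{equation}
and interpolate with $\Phi_*$ by a cutoff in $r_0\le|x|\le2r_0$. The differences $\Gamma-\gamma_0$, $e-e^0$ and $\tilde X^a-\tilde X_*$ are $O(\delta^3)$, together with their derivatives in the labels. Extending $\tilde X^a-\tilde X_*$ to $\frac12\le|y|\le3$ gives $\tilde\Phi$. This proves (i) on $2\mathcal D$.

By Lemma \ref{holo}, $\mathbf r$ is holomorphic and polynomially bounded in $H^5$ on $2\mathcal D$. It is $O(\ep^{N'-4})$ in $L^2$ for real $(z,\vartheta)$. The two-constants theorem in each variable, followed by interpolation between $L^2$ and $H^5$, gives $\|\mathbf r\|_{H^4}\le C\ep^{c'N'-c}$ on $\mathcal D$ with an absolute $c'>0$. For large $N'$ this is (iii).

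Finally, \eqref{curve} and the last paragraph of Step 3 give \eqref{law} and the bound on $u^s\circ X^a$. For small $\ep$ the constants depend only on $\gamma_0$ and $q$. Since $\Gamma(0)=\gamma_0+O(\ep)$ and $\lambda(\Gamma-\gamma_0)=o(1)$, integration gives $\Gamma(t)=\gamma_0+\frac12\lambda t\,\gamma_0'\times\gamma_0''+O(t+\ep)$. This implies \eqref{track}, because $(\lambda t)^2\le t$.
\end{proof}

\section{The linearized equation}

We fix $W$ as in Proposition \ref{approx} and look for a solution of \eqref{lag} of the form $X=X^a+dX^a\zeta$, $\tilde X=\tilde X^a+\eta$. From now on $\eta$ denotes this displacement. Vectors and forms near the core are written in the coordinates $(y,y_3)$, where $y_3=s/\ep$. A superscript $h$ denotes the first two components. We dilate $\R^3$ by $\ep^{-1}$ and express the matrix $G$ of Section 2 in these coordinates. Thus $G=\sqrt{\det g}\,g^{-1}$, where $g$ is the metric induced by $\ep^{-1}$ times the map \eqref{Phi}, and $\sqrt{\det g}=\cJ$ on $M$.

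Displacing the core by $dX^a\zeta$ changes the Eulerian velocity, to first order, by the Leray projection of $dX^a\zeta\times\omega^c$. As a one-form in the labels, this last field is
\[
m=-\iota_\zeta\beta=-2J\zeta^h\cdot dy ,
\]
extended by zero. Let $\varphi\in\dot H^1$ solve $\dv G(m-d\varphi)=0$, and put $\mathcal T\zeta=\cJ^{-1}G(m-d\varphi)|_M$. Because
\[
(\partial_t+W)(dX^a\zeta)=dX^a(\partial_t\zeta+[W,\zeta])+\zeta\cdot\nabla\big((\partial_t+W)X^a\big),
\]
equation \eqref{lag} becomes, for $\xi=(\zeta,\eta)$ and with the convention $\Theta\eta=0$,
\begin{equation}\label{pert}
\partial_t\xi+\ep^{-2}\Theta\xi=\mathcal P(t)\xi+\mathcal G(t,\xi),\qquad
\mathcal P\xi=\begin{pmatrix}\ep^{-2}\mathcal T\zeta-[W_1,\zeta]+B_1\eta\\ B_2\zeta+B_3\eta\end{pmatrix}.
\end{equation}
Here $B_1\eta$ is $(dX^a)^{-1}$ times the variation of $u^s$ at $X^a$, and $B_2\zeta$ is the variation of $u^c$ at $\tilde X^a$. The operator $B_3$ is the derivative of $u\circ\tilde X$ with respect to $\tilde X$. The term $\mathcal G$ is the sum of $\mathbf r$, of $\zeta\cdot\nabla\mathbf r$ in the core, and of the quadratic Taylor remainder of $F$, with the core component multiplied by $(dX^a)^{-1}$.

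All these operators are holomorphic in $(z,\vartheta)\in\mathcal D$. We expand $\zeta=\sum\zeta_k(y)e^{iks}$ and count $\eta$ as having frequency $0$. A real shift $\vartheta$ conjugates each operator by a translation. Hence the block that maps frequency $k'$ to frequency $k$ is $e^{i(k-k')\vartheta}$ times its value at $\vartheta=0$, also for complex $\vartheta$. Taking $\vartheta=\pm4i\sigma$, we obtain the following principle:
\begin{equation}\label{shift}
\text{a bound on a block, uniform on $\mathcal D$, gains a factor $e^{-4\sigma|k-k'|}$ at $\vartheta=0$.}
\end{equation}
The same holds for multilinear maps, with $k'$ the sum of the input frequencies.

Fix $c_1\ge3$ such that, for $0\le t\le t_*$, the map $F$ and its Lipschitz constant are bounded by $\ep^{-c_1}$ on the $H^3$ ball of radius $\ep^{c_1}$ around $\bX^a(t)$. By Lemma \ref{holo}, $c_1$ does not depend on $N$ or $b$. Set
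\[
K=\ep^{-c_1-3},\quad p=\lceil\log_2K\rceil,\quad
\mathcal C=\Big\{\nu\in\C:\operatorname{Re}\nu\ge|\nu|\sin\frac\pi{4p}\Big\},\quad A_k=\Lambda\br k .
\]
The cone $\mathcal C$ is closed under addition, and $p\le C\lambda$.

\subsection{The straight tube}
Let $P_k$ be the orthogonal projection of $L^2(\R^2;\C^3)$ onto the fields satisfying $\dv_yv^h+i\ep kv_3=0$. Let $H_k$ be the closure of the set of fields
\[
v=P_km=m-(\nabla_y\varphi_0,i\ep k\varphi_0),\qquad m\in L^2(D;\C^2).
\]
We write $\|\cdot\|$ for the $L^2$ norm. The linearized operator of the straight tube is $\ep^{-2}\cL_k$, where
\[
\cL_kv=-\Theta v-2P_k(\mathbf 1_DJv^h).
\]
It is skew-adjoint on $H_k$ and commutes with $\Theta$. Let $\Pi$ be the orthogonal projection onto $\{P_k(c\mathbf 1_D):c\in\C^2\}$. These fields have angular modes $\pm1$ and describe the bending of the tube.

\begin{lemma}\label{straight}
Let $v=P_km$, with $\varphi_0$ decaying at infinity.
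\begin{enumerate}
\item[(a)] For $|y|\ge2$ one has $|y||\varphi_0|+|y|^2|v|\le C\|v\|$.
\item[(b)] If $v=\Pi v$, then $v^h$ is even in $y$ and $\|v_3\|\lesssim\ep|k|\,\|v\|$.
\item[(c)] If $\ep|k|\le1$, then every $v$ in the domain of $\cL_k$ with no axisymmetric part satisfies
\[
\|(1-\Pi)v\|\le C\|\cL_kv\|+C\ep|k|\,\|v\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varkappa=\ep|k|$.

(a) Let $\varphi^l$ be the angular Fourier coefficients of $\varphi_0$. The energy outside $D$ controls $\sum|l||\varphi^l(1)|^2$. For $l\ne0$ the maximum principle gives $|\varphi^l(r)|\le r^{-|l|}|\varphi^l(1)|$. For $l=0$, the flux of $v$ through $\partial D$ is at most $C\varkappa\|v\|$ by the divergence theorem. So $\varphi^0=0$ outside $D$ if $k=0$. Otherwise, in terms of modified Bessel functions,
\[
|\varphi^0(r)|\le C\|v\|\,K_0(\varkappa r)/K_1(\varkappa)\le C\|v\|/r .
\]
The bound on $v$ follows from the interior gradient estimate for the harmonic function $\varphi_0e^{i\ep ky_3}$.

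(b) The parity is clear, and the estimate is trivial unless $0<\varkappa\le1$. For $v=P_k(c\mathbf 1_D)$ we have $\|v\|^2\ge(\mathsf Qc,c)=\frac\pi2|c|^2$. Plancherel's formula gives $\|v_3\|^2\le C\varkappa^2\ln(2/\varkappa)|c|^2$, and $\varkappa\ge\ep$.

(c) The operator $f\mapsto(P_kf)^h|_D-\mathsf Qf$ is given by a Fourier multiplier bounded by $\varkappa^2/(|\xi|^2+\varkappa^2)$. Since $\|\hat f\|_\infty\le C\|f\|$ for $f\in L^2(D)$, its norm is at most $C\varkappa^2\ln(2/\varkappa)\le C\varkappa$.

Let $v$ have angular mode $l\ne0$. Put $f=v^h|_D$ and $\mathcal E=\|\cL_kv\|+\varkappa\|v\|$. Restrict the identity
\[
ilv=-\cL_kv-2P_k(\mathbf 1_DJf)
\]
to $D$. This gives $\|\cL f\|\le C\mathcal E$. By Lemma \ref{planar}, $f$ is within $C\mathcal E$ of a constant. The same identity then shows that $v$ is within $C\mathcal E$ of the range of $\Pi$.
\end{proof}

A bending of the tube responds much more strongly to forcing than the other motions do. We give it a smaller weight by using on $H_k$ the norm
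\[
\tn v_k=\|(1-\Pi)v\|+w_k\|v\|,\qquad w_k=\min\{1,\Lambda^{1/4}\ep\br k\}.
\]
For $\nu\in\mathcal C$ put $R_k=(\nu+A_k-\ep^{-2}\cL_k)^{-1}$.

\begin{lemma}\label{res}
Uniformly in $k$ and $\nu\in\mathcal C$, we have $\|R_k\|\le A_k^{-1}$, $\|\cL_kR_k\|\lesssim\ep^2$, and
\begin{equation}\label{resb}
\tn{\Theta R_kg}_k\lesssim\ep^2\|g\|+w_k\big(A_k^{-1}\|\Pi g\|+\ep\Lambda^{-1/2}\|g\|\big).
\end{equation}
If $g$ has no axisymmetric part, then $R_kg$ also satisfies \eqref{resb}.
\end{lemma}

\begin{proof}
The first two bounds follow from skew-adjointness, since $|\nu+A_k|\le Cp\operatorname{Re}(\nu+A_k)$. As $\Theta+\cL_k$ is bounded, they give $\|\Theta R_kg\|\lesssim\ep^2\|g\|+\|R_kg\|$. If $w_k=1$, then $A_k^{-1}\le\ep\Lambda^{-3/4}$ and \eqref{resb} follows.

Suppose $w_k<1$, so that $\ep|k|\le\Lambda^{-1/4}$. Let $g$ have angular mode $l\neq0$, and put $v=R_kg$. For $|l|\ge2$ we have $\Pi v=0$, and Lemma \ref{straight}(c) gives $\|v\|\lesssim\ep^2\|g\|$. For $|l|=1$ it gives $\|(1-\Pi)v\|\lesssim\ep^2\|g\|+\ep|k|\|v\|$. Hence
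\[
A_k\|v\|^2\le|(g,v)|\lesssim\big(\|\Pi g\|+\ep|k|\|g\|\big)\|v\|+\ep^2\|g\|^2 .
\]
It follows that $\|v\|\lesssim A_k^{-1}\|\Pi g\|+\ep\Lambda^{-1/2}\|g\|$. Since $\ep|k|\le w_k$, this proves both claims.
\end{proof}

\subsection{The curved tube}
Let $H=\bigoplus_kH_ke^{iks}$, and let $P$ be the orthogonal projection onto $H$. It commutes with rotations and annihilates gradients. Given $\zeta$, we write $v=Pm$.

\begin{lemma}\label{compare}
Uniformly on $\mathcal D$, we have $\|\mathcal T\zeta\|_{L^2(M)}\lesssim\|v\|$ and $\cJ(\mathcal T\zeta)^h=(v+Sv)^h|_M$, where $S$ is an operator on $H$ with
\[
\|S\|\lesssim\ep,\qquad \|\Pi S_{kk'}\Pi\|\lesssim\ep^2(\br k+\br{k'}).
\]
\end{lemma}

\begin{proof}
By \eqref{Phi} and Proposition \ref{approx}(ii), for $|y|\le r_0/\ep$,
\begin{equation}\label{G}
G=I+\ep G_1+O_*(\ep^2\br y^2),\qquad G_1=O_*(\br y),
\end{equation}
and the horizontal block of $G_1$ is odd in $y$. Indeed, this block is linear in $\kappa\bn\cdot(y\cdot e)$ and $\partial_yZ_0$.

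Let $\chi$ be a radial cutoff at scale $1/\ep$, equal to $1$ for $|y|\le r_0/2\ep$ and to $0$ for $|y|\ge r_0/\ep$. Write $v=m-d\varphi_0$. The form $\tilde v=m-d(\chi\varphi_0)$ can be regarded as a form on the dilated $\R^3$. Lemma \ref{straight}(a) gives
\begin{equation}\label{tails}
\ep\|\br y\tilde v\|+\|v\|_{L^2(|y|\ge r_0/2\ep)}+\|\varphi_0\,d\chi\|\lesssim\ep\|v\| .
\end{equation}
Write $m-d\varphi=\tilde v-d\varphi_1$. For every test function $\phi$ and every constant $c$,
\[
\int G\,d\varphi_1\cdot d\phi=\int G\tilde v\cdot d\phi=\int(G-I)\tilde v\cdot d\phi-\int\varphi_0\,d\chi\cdot d\phi-\int(\phi-c)\,v\cdot d\chi .
\]
We use Poincar\'e's inequality on the shell containing the support of $d\chi$, together with \eqref{G} and \eqref{tails}. This gives $\|d\varphi_1\|\lesssim\ep\|v\|$, which proves the first claim.

For a second horizontal form $m'$ on $M$, with corresponding $v',\tilde v',\varphi_1'$, we get
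\begin{align*}
\int G(m-d\varphi)\cdot m'&=\int G\tilde v\cdot\tilde v'-\int G\,d\varphi_1\cdot d\varphi_1'\\
&=\int v\cdot v'+\ep\int G_1\tilde v\cdot\tilde v'+O_*(\ep^2\|v\|\|v'\|).
\end{align*}
The last two terms are $O_*(\ep\|v\|\|v'\|)$, and the Riesz representation theorem defines $S$. Suppose that $v$ and $v'$ are single Fourier modes in the range of $\Pi$. The horizontal block of $G_1$ then contributes nothing, by parity. The other entries multiply $\tilde v_3=\chi v_3$ or $\tilde v_3'=\chi v_3'$. Lemma \ref{straight}(b) gives the last estimate.
\end{proof}

Since the flow of $W_1$ preserves $\beta$, the form $-2J[W_1,\zeta]^h\cdot dy$ is the Lie derivative $\mathrm{Lie}_{W_1}m$. Extend $\Omega_1$ and $\mu$ to $|y|\le2$ as we did $Z$. Lie derivatives of exact forms are exact, so $P\,\mathrm{Lie}_{W_1}m=P\,\mathrm{Lie}_{W_1}v$. Therefore
\begin{equation}\label{proj}
-2PJ\big(\ep^{-2}\mathcal T\zeta-\ep^{-2}\Theta\zeta-[W_1,\zeta]\big)^h_k=\ep^{-2}\cL_kv_k+\sum_{k'}\mathcal K_{kk'}v_{k'},
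\end{equation}
where
\begin{equation}\label{K}
(\mathcal Kv)_k=\ep^{-2}(\cL_k+\Theta)(Sv)_k-2P\Big(\mathbf 1_D\frac{\cJ^{-1}-1}{\ep^2}J(v+Sv)^h\Big)_k-P(\mathrm{Lie}_{W_1}v)_k .
\end{equation}

\begin{lemma}\label{small}
For $\vartheta=0$, $|z|\le4t_*/\delta$ and $\nu\in\mathcal C$,
\begin{gather*}
\tn{R_k\mathcal K_{kk'}v}_k\lesssim\Lambda^{-1/4}e^{-3\sigma|k-k'|}\tn v_{k'},\qquad
\tn{R_kPJ(B_1\eta)^h_k}_k\lesssim\Lambda^{-1/4}e^{-3\sigma|k|}\|\eta\|_{H^3},\\
\|B_2\zeta\|_{H^3}\lesssim\ep\|Pm\|,\qquad \|B_3\eta\|_{H^3}\lesssim\|\eta\|_{H^3}.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{shift}, it suffices to prove the estimates on $\mathcal D$ without the exponential factors. We may also ignore fixed powers of $\br{k-k'}$, and so replace $\br{k'}$ and $w_{k'}$ by $\br k$ and $w_k$.

Let $\tn v_{k'}=1$, and let $\bar v$ be the axisymmetric part of $v$. The definitions and Lemma \ref{straight}(b) give
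\[
\ep\|v\|\le\Lambda^{-1/4},\qquad w_k\|v\|+\|\bar v\|+\|v_3\|\lesssim1,\qquad w_k/A_k\le\ep\Lambda^{-3/4}.
\]
By Lemma \ref{res}, we have $\tn{R_kg}_k\lesssim\Lambda^{-1/4}$ for each of the following three types of $g$.
\begin{enumerate}
\item[(A)] $\|g\|\lesssim\br k$.
\item[(B)] $g=\Theta g'$, or $g=g'$ has no axisymmetric part, where $\|g'\|\lesssim\ep^{-1}(1+\|v\|)$ and $\|\Pi g'\|\lesssim\ep^{-1}$.
\item[(C)] $g=\ep^{-2}\cL_kg'$ with $\|g'\|\lesssim\ep\|v\|$.
\end{enumerate}
We show that $\mathcal K_{kk'}v$ is a sum of such terms. According as $w_{k'}=1$ or $w_{k'}<1$,
\begin{equation}\label{alt}
\|v\|\le1\qquad\text{or}\qquad\br{k'}\|v\|\le\ep^{-1}.
\end{equation}

Lemma \ref{compare} and \eqref{alt} give $\|\Pi S_{kk'}v\|\lesssim\ep$. So the first term of \eqref{K} is the sum of a term of type (C) and one of type (B).

An operator of norm $O_*(\ep\br k)$ maps $v$ to a term of type (A). An operator of norm $O_*(\br k)$ that commutes with rotations maps $\bar v$ to type (A). By \eqref{alt}, it maps $v-\bar v$ to type (A) or (B). In view of Proposition \ref{approx}(ii), these two observations cover the second term of \eqref{K}. They also cover the first three terms of
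\[
\mathrm{Lie}_{W_1}v=\mu\,\partial_sv+v_3\,\partial_s\mu\,dy_3+v(\partial_\theta)\,d\Omega_1+\Theta(\Omega_1v)+\ep^{-1}v_3\nabla_y\mu\cdot dy .
\]
The fourth term is of type (B). In the fifth, the contribution of $\mu-\mu_0$ is of type (A), and the non-axisymmetric part of $\ep^{-1}v_3\nabla_y\mu_0\cdot dy$ is of type (B). Its axisymmetric part has the form $f(r)e^{iks}dr$, with $f$ supported in $r\le2$ and $\|f\|\lesssim\ep^{-1}$. Modulo an exact form, it equals $i\ep k\,e^{iks}(\int_r^2f)\,dy_3$, which is of type (A). This proves the first estimate.

Near the core, the variation of $u^s$ is a smooth field whose derivatives are $O_*(\|\eta\|_{H^3})$. For $\|\eta\|_{H^3}=1$ it follows that $(B_1\eta)^h=\ep^{-1}c(s)+O_*(1)$, with $c=O_*(1)$ independent of $y$. These terms are of types (B) and (A), with $v=0$.

Each component of $u^c$ at a point of the sheath has the form $\int_M\beta\wedge X^*\alpha$. The one-form $\alpha$ is smooth near the core, and its derivatives, including those in the labels of the sheath, are $O_*(1)$. The variation of this integral is $\pm\int m\wedge d\alpha'$, where $\alpha'$ is the pullback of $\alpha$ by \eqref{Phi}. Subtract from $\alpha'$ the closed form
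\[
\alpha_\Gamma(\partial_s\Gamma)\,ds+d\big(\ep\,\alpha_\Gamma(y\cdot e)\big).
\]
In the coordinates $(y,y_3)$, the remainder $\alpha''$ and its derivatives are $O_*(\ep^2)$ for $|y|\le2$. Let $\chi$ be a cutoff supported there and equal to $1$ on $D$. Then
\[
\Big|\int m\wedge d\alpha'\Big|=\Big|\int Pm\wedge d(\chi\alpha'')\Big|\lesssim\ep^2\int_{|y|\le2}|Pm|\,dy\,dy_3\lesssim\ep\|Pm\|_{L^2(dy\,ds)} .
\]
This bounds $B_2$. The bound on $B_3$ is part of Lemma \ref{holo}.
\end{proof}

\subsection{Inversion on superpositions of exponentials}
For a Banach space $\mathcal Z$, let $\mathcal A(\mathcal Z)$ be the space of $\mathcal Z$-valued measures on $\mathcal C$ that have a Bochner integrable density with respect to some finite positive measure. We use the total variation norm. An element $f$ represents the function
\[
\check f(t)=\int_{\mathcal C}e^{\nu(t-t_*)}\,df(\nu),\qquad t\le t_*,
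\]
and $\|\check f(t)\|\le\|f\|$. Convolution of measures corresponds to multiplication of functions. Thus $\mathcal A=\mathcal A(\C)$ is a Banach algebra, and bounded multilinear maps extend to these spaces with the same norm. In particular, elements of small norm can be substituted in a convergent power series, and this operation commutes with evaluation at $t$.

\begin{lemma}\label{clock}
There is $\mathfrak t\in\mathcal A$, invariant under complex conjugation, such that
\[
\|\mathfrak t\|\le Cp\,t_*\le t_*/\delta,\qquad |\check{\mathfrak t}(t)-t|\le e^{-K}\quad\text{for }0\le t\le t_* .
\]
\end{lemma}

\begin{proof}
Let $\alpha=\pi/4p$, and consider $f(w)=w(1-\exp(-w^{-p}))$ on the sector $|\arg w|\le\alpha$. There $\operatorname{Re}w^{-p}\ge|w|^{-p}/\sqrt2$. Consequently
\[
|f(w)|\le2|w|\min\{1,|w|^{-p}\},\qquad |f'(w)|\le Cp\min\{1,|w|^{-p}\}.
\]
The functions $\rho\mapsto f(\rho e^{\pm i\alpha})\mathbf 1_{\rho>0}$ therefore have norm at most $Cp$ in $H^1(\R)$, and their Fourier transforms have norm at most $Cp$ in $L^1$.

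For $w>0$ and $w'=\rho e^{i\alpha}$ we have
\[
\frac1{w-w'}=ie^{-i\alpha}\int_0^\infty\exp(-ie^{-i\alpha}xw)\,e^{ix\rho}\,dx ,
\]
and the conjugate formula holds on the other edge of the sector. Insert these in Cauchy's formula. We obtain $f(w)=\int e^{-\nu w}d\mathfrak f(\nu)$ for $w\ge0$, where $\mathfrak f$ is a measure of total variation at most $Cp$ on the two boundary rays of $\mathcal C$.

Finally, $|f(w)-w|\le\exp(-2^p)\le e^{-K}$ for $0\le w\le\frac12$. We take $\check{\mathfrak t}(t)=t_*-2t_*f\big((t_*-t)/2t_*\big)$.
\end{proof}

From now on $\vartheta=0$. Put
\[
\|\xi\|_{\sigma'}=\sum_ke^{\sigma'|k|}\|\zeta_k\|_{H^3(D)}+\|\eta\|_{H^3(\tilde M)},
\]
using rotation invariant Sobolev norms on $D$. Let $\mathcal Z$ be the space of those $\xi$ with $\zeta_k=0$ for $|k|>K$, with the norm $\|\cdot\|_\sigma$. Let $\mathsf P_K$ be the truncation to $|k|\le K$. Let $A$ be multiplication by $A_k$ at frequency $k$, and set
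\[
\hat{\mathcal P}(z)=\mathsf P_Ke^{-zA}\mathcal P(z)e^{zA},\qquad \hat{\mathcal G}(z,\xi)=\mathsf P_Ke^{-zA}\mathcal G(z,e^{zA}\xi).
\]
For $|z|\le4t_*/\delta$ we have $\Lambda|z|\le\sigma/2$. Conjugation by $e^{zA}$ thus amounts to replacing $\sigma$ by some $\sigma'\in[\sigma/2,3\sigma/2]$. The weights then cost at most $Ce^{3\sigma|k-k'|/2}$ on each block, which \eqref{shift} absorbs. Summing over $k$ costs $C/\sigma$.

Let $R^\circ$ be the multiplier $(\nu+A+\ep^{-2}\Theta)^{-1}$ on $\mathcal A(\mathcal Z)$. Since $\Theta$ is skew-adjoint on each $H^j(D)$, at frequency $k$ we have
\begin{equation}\label{Rcirc}
\|R^\circ\|\le A_k^{-1},\qquad\|\Theta R^\circ\|\lesssim\ep^2 .
\end{equation}
In particular $\hat{\mathcal P}(\mathfrak t)R^\circ$ is bounded on $\mathcal A(\mathcal Z)$.

\begin{proposition}\label{inverse}
The operator $I-\hat{\mathcal P}(\mathfrak t)R^\circ$ is invertible on $\mathcal A(\mathcal Z)$, and its inverse is polynomially bounded.
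\end{proposition}

\begin{proof}
Suppose $g-\hat{\mathcal P}(\mathfrak t)R^\circ g=f$, and put $\xi=(\zeta,\eta)=R^\circ g$. All norms below are summed in $k$ with the weight $e^{\sigma|k|}$ and integrated in $\nu$.

\emph{Step 1: an estimate for the velocity.} Let $[\xi]$ be the seminorm formed from $\tn{v_k}_k$ and $\|\eta\|_{H^3}$. Apply $-2PJ$ to the horizontal part of the equation for $\zeta$. By \eqref{proj}, the result is an equation for $(\nu+A_k-\ep^{-2}\cL_k)v_k$, which we multiply by $R_k$. We multiply the equation for $\eta$ by $(\nu+\Lambda)^{-1}$.

Expand the operators on the right in powers of $z$. By Cauchy's estimate, the coefficient of $z^j$ obeys the bounds of Lemma \ref{small} with an additional factor $(4t_*/\delta)^{-j}$. These bounds are uniform in the point $\nu$ at which $R_k$ is evaluated, and $\|\mathfrak t^j\|\le(t_*/\delta)^j$. Hence $[\xi]\le O_*(\Lambda^{-1/4})[\xi]+C\|f\|$, and so
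\[
[\xi]\le C\|f\| .
\]
Since $w_k\ge\ep$, Lemma \ref{compare} bounds $\mathcal T\zeta$ in $L^2$ by $C\ep^{-c}\|f\|$.

\emph{Step 2: regularity.} Derivatives in $s$ cost at most a factor $K$, which is polynomially bounded. Let $H^j_+$ be the space of fields on $D$ such that $\zeta$, $\Theta\zeta$ and $\dv_y\zeta^h$ belong to $H^j$. Suppressing the truncation and the conjugation, we have
\[
\zeta+R^\circ[W_1,\zeta]=R^\circ\big(\ep^{-2}\mathcal T\zeta+B_1\eta+f\big).
\]
The only derivatives of $\zeta$ in $[W_1,\zeta]$ are $\Theta(\Omega_1\zeta)$ and $\mu\partial_s\zeta$. Moreover,
\[
\Theta[W_1,\zeta]=[W_1,\Theta\zeta]+[\Theta W_1,\zeta],\qquad \dv_y[W_1,\zeta]^h=W_1\dv_y\zeta^h+\nabla_y\mu\cdot\partial_s\zeta^h .
\]
By \eqref{Rcirc}, the map $\zeta\mapsto R^\circ[W_1,\zeta]$ has norm $O_*(\ep^2+\Lambda^{-1})$ on $H^j$ and on $H^j_+$, so it can be absorbed. Step 1 thus bounds $\zeta$ in $L^2$. For $j\le2$ we claim that the maps
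\[
R^\circ\mathcal T:H^j\to H^j_+,\qquad \mathcal T:H^j_+\to H^{j+1}
\]
are polynomially bounded.

The first claim follows from \eqref{ell}, \eqref{Rcirc} and $\dv(\cJ\mathcal T\zeta)=0$. For the second, let $\zeta\in H^j_+$. The radial component of $\zeta$ is then in $H^{j+1}$ near $\partial D$. Solving a Neumann problem, we write $\zeta^h=\nabla_yf_1+J\nabla_yf_2$ with $f_1\in H^{j+2}$ and $f_2\in H^{j+1}\cap H^1_0$. The form $m$ differs by the exact form $2\,d(\mathbf 1_Df_2)$ from
\[
-2J\nabla_yf_1\cdot dy-2\partial_sf_2\,ds\in H^{j+1}.
\]
An exact form does not change $m-d\varphi$, so \eqref{ell} proves the claim.

Using the two claims alternately, we bound $\zeta$ in $H^0_+,H^1,\dots,H^2_+,H^3$ by $C\ep^{-c}\|f\|$. In the identity $g=f+\hat{\mathcal P}(\mathfrak t)\xi$, the only term not yet controlled is $\Omega_1\Theta R^\circ g=O_*(\ep^2\|g\|)$. Hence $\|g\|\le C\ep^{-c}\|f\|$.

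\emph{Step 3: existence.} Since $\mathcal C+[0,\infty)\subset\mathcal C$, this estimate holds uniformly when $\nu$ is replaced by $\nu+\nu_0$ in $R^\circ$, for any $\nu_0\ge0$. For very large $\nu_0$ we have $\|\hat{\mathcal P}(\mathfrak t)R^\circ\|<1$. The method of continuity gives invertibility at $\nu_0=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The exponents in our polynomial bounds depend only on $c_1$. We choose $N$ large compared with them, then $b$ small, and finally $\ep$ small.

\emph{Step 1: a solution in $\mathcal A(\mathcal Z)$.} By Lemma \ref{holo} and Proposition \ref{approx}(iii), the Taylor terms of $\xi\mapsto\mathcal G$ of degrees $0$ and $1$ have norm at most $\ep^{N-c}$ in $H^3$, uniformly on $\mathcal D$. The symmetric multilinear term of degree $j\ge2$ has norm at most $\ep^{-cj}$. We apply \eqref{shift} to these terms, and use $\|\zeta_ke^{iks}\|_{H^3(M)}\le CK^3\|\zeta_k\|_{H^3(D)}$ for $|k|\le K$. It follows that the same bounds, with a larger $c$, hold in the norms $\|\cdot\|_{\sigma'}$, $\sigma/2\le\sigma'\le3\sigma/2$, for arguments with frequencies $|k|\le K$.

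We may therefore substitute $\mathfrak t$ for $z$, and a small element of $\mathcal A(\mathcal Z)$ for $\xi$, in $\hat{\mathcal G}$. By Proposition \ref{inverse}, the map
\[
g\longmapsto\big(I-\hat{\mathcal P}(\mathfrak t)R^\circ\big)^{-1}\hat{\mathcal G}(\mathfrak t,R^\circ g)
\]
is a contraction of the ball of radius $\ep^{N/2}$ in $\mathcal A(\mathcal Z)$. Let $g$ be its fixed point. By uniqueness, $g$ is invariant under complex conjugation. The function $\xi_1(t)$ represented by $R^\circ g$ is thus real, and it satisfies
\begin{equation}\label{fixed}
(\partial_t+A+\ep^{-2}\Theta)\xi_1=\hat{\mathcal P}(\check{\mathfrak t}(t))\xi_1+\hat{\mathcal G}(\check{\mathfrak t}(t),\xi_1).
\end{equation}

\emph{Step 2: an exponentially accurate solution.} For $0\le t\le t_*$ put $(\zeta,\eta)=e^{tA}\xi_1(t)$ and
\[
\bX^b=(X^a+dX^a\zeta,\ \tilde X^a+\eta).
\]
Then $\|\bX^b-\bX^a\|_{H^3}\le\frac12\ep^{c_1}$. The equation that \eqref{fixed} gives for $(\zeta,\eta)$ differs from \eqref{pert} in two ways. First, $\check{\mathfrak t}(t)$ appears in place of $t$. By Lemma \ref{clock} and Cauchy's estimate in $z$, this causes an error of at most $\ep^{-c}e^{-K}$ in $H^3$. Second, the frequencies $|k|>K$ have been removed from the right side. That side is polynomially bounded in $\|\cdot\|_{\sigma/2}$, so this error is at most $\ep^{-c}e^{-\sigma K/4}$. Since $\sigma K\ge\ep^{-c_1-2}$, the pair $\bX^b$ solves \eqref{lag} with an error of at most $\exp(-\ep^{-c_1-1})$ in $H^3$.

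\emph{Step 3: the exact solution.} We solve \eqref{lag} with $\bX(0)=\bX^b(0)$. The field $W$ is tangent to $\partial M$, rotations are isometries of $H^3(M)$, and $t_*\|W_1\|_{C^3}=o(1)$. Hence transport by $W$ has norm at most $2$ on $H^3(M)$ over $[0,t_*]$. Picard iteration and Gronwall's inequality give a solution satisfying
\[
\|\bX(t)-\bX^b(t)\|_{H^3}\le2\exp\big(2\ep^{-c_1}-\ep^{-c_1-1}\big)
\]
as long as $\|\bX-\bX^a\|_{H^3}\le\ep^{c_1}$. The solution therefore exists on all of $[0,t_*]$, and $\bX=\bX^a+O(\ep^3)$ in $C^1$. In particular, $X$ and $\tilde X$ are embeddings with disjoint images. By Lemma \ref{holo} and Section 1.2, the associated velocity belongs to $L^\infty(0,t_*;L^2\cap W^{1,\infty})$ and solves \eqref{euler}.

It remains to check the three assertions. By \eqref{omega},
\[
\omega^c\circ X=\frac{2\,\partial_sX}{\det dX},\qquad \omega^s\circ\tilde X=\frac{2\delta\,\partial_s\tilde X}{\det d\tilde X},\qquad \int|\omega^s|=2\delta\int_{\tilde M}|\partial_s\tilde X| .
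\]
We have $X=\Gamma+\ep y\cdot e+O_*(\ep^2)$ and $\tilde X=\tilde X_*+O(\delta^3)$ in $C^1$. These formulas give (1) and the statements on $\omega^s$ in (2). The bound on $u^s$ and assertion (3) follow from the last sentence of Proposition \ref{approx}. This proves Theorem \ref{main}. \qed

\end{document}
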